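# Reshetikhin–Turaev invariants separate all tangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The 1-dimensional Tangle Hypothesis attaches a tangle invariant to each dualizable object of a braided monoidal category. We prove that the invariants coming from Drinfeld doubles of finite groups separate all framed oriented tangles, and in particular all knots and links. Thus the free rigid braided category on one object maps faithfully to a product of modular fusion categories. We deduce this from a theorem on topological field theories: a compact oriented 3-manifold with no closed prime summand is determined, relative to its boundary, by its Dijkgraaf–Witten invariants.

## Introduction

Counting homomorphisms from a knot group to a finite group is one of the oldest ways to tell knots apart. Through the work of Freyd–Yetter [FY], Reshetikhin–Turaev [RT] and Shum [Sh], these counts and the Jones polynomial became instances of one construction: an object $V$ of a ribbon category determines a functor $Z_V$ on framed oriented tangles. Ayala–Francis [AF] proved the universal form of this construction. Their tangle category $\mathsf{Bord}_1^{\mathsf{fr}}(\mathbb R^2)$ is the free rigid braided monoidal $(\infty,1)$-category on one object.

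This universal property produces invariants, but does not say how much they see. The identity functor is a complete invariant for a trivial reason. The real question is whether finite-dimensional targets suffice. For knots and finite groups, it was raised by Eisermann [Ei].

For a finite group $G$, let $\mathcal Z_G$ be the category of finite-dimensional complex representations of its Drinfeld double. This is a unitary modular fusion category. Our main result is the following.

**Theorem 0.1 (Completeness).** *Let $T$ and $T'$ be framed oriented tangles with the same source and target. If $Z_V(T)=Z_V(T')$ for every finite group $G$ and every $V\in\mathcal Z_G$, then $T$ and $T'$ are isotopic. In particular, these invariants classify framed oriented links in $S^3$.*

**Corollary 0.2.** *The functors $\mathsf{Bord}_1^{\mathsf{fr}}(\mathbb R^2)\to\mathcal Z_G$ supplied by the Tangle Hypothesis are jointly faithful on the homotopy category.*

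Theorem 0.1 follows from a result that applies to 3-manifolds with boundary of any genus, and hence to links, tangles and graphs in arbitrary 3-manifolds whenever their exteriors have no closed summand.

**Theorem 0.3.** *Let $M$ and $M'$ be compact connected oriented 3-manifolds with the same nonempty boundary $\Sigma$, no component of which is a sphere. Assume that neither has a closed prime summand. If untwisted Dijkgraaf–Witten theory assigns the same vector to $M$ and $M'$ for every finite group, then there is a diffeomorphism $M\to M'$ which is the identity on $\Sigma$.*

**Remark 0.4.** Closed summands must be excluded. The lens spaces $L(5,1)$ and $L(5,2)$ have the same fundamental group. Funar [Fu] even found non-homeomorphic torus bundles with the same Turaev–Viro invariants for every spherical fusion category.

**Remark 0.5.** We do not prove that quantum groups of simple Lie algebras, or Vassiliev invariants, separate knots. Corollary 0.2 concerns only the path components of the spaces of tangles.

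**Question 0.6.** Do the characteristic classes of [AF], for targets satisfying suitable finiteness conditions, detect all of the homology of the space of framed links in $\mathbb R^3$?

### Earlier work

Theorem 0.3 is a profinite counterpart of Waldhausen's classification of Haken manifolds by their peripheral systems [Wa]. Calegari–Freedman–Walker [CFW] used Dijkgraaf–Witten vectors to detect compressing disks. Finite quotients were known to determine torus knots and the figure-eight knot [BF, BR], and Wilkes treated graph knots [Wi]. We rely on the profinite detection of the prime and JSJ decompositions by Wilton–Zalesskii [WZ3]. We also rely on work of Liu [Li], who showed that finite quotients determine a hyperbolic 3-manifold up to finite ambiguity. Xu extended that result to compact 3-manifolds [Xu].

We also recall a 2026 announcement by Xu that lattices in $\mathrm{PSL}_2(\mathbb C)$ are profinitely rigid among themselves, with $\mathrm{Out}(\widehat\Gamma)=\mathrm{Out}(\Gamma)$. That statement contains our Theorem 4.1. We claim no priority for Theorem 4.1, nor for the plan of comparing two virtual fibrations and intersecting curves in a fiber. We prove it in full, so that nothing here depends on the announcement. The results we put forward as new are 0.1–0.3.

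### Outline of the proof

Equality of the invariants gives an isomorphism $\Phi$ of profinite fundamental groups which is the identity on the boundary. We spread this control inward.

1. Suppose that $\Phi$ matches one discrete element of a hyperbolic piece with a discrete element. Lefschetz numbers then show that it matches the closed orbits of every virtual fibration.
2. Some closed orbit of one fibration lies in the fiber of another. Intersection numbers in that fiber force $\Phi$ to be discrete on the whole piece.
3. Control passes across Seifert pieces through their fiber slopes, and diffeomorphisms of the pieces glue.
4. Attaching rigid caps reduces manifolds with boundary to the situation of the preceding steps.

### Linear overview

**Section 1** passes from invariants to profinite groups. **Section 2** gives criteria for a profinite element to be discrete. **Section 3** studies fibered manifolds, **Section 4** hyperbolic pieces, and **Section 5** torus decompositions. **Section 6** proves the main theorems.

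### Notation

- All manifolds are oriented. A *cusped* manifold is a compact 3-manifold with nonempty toral boundary whose interior is hyperbolic of finite volume.
- Our discrete groups $\Gamma$ are residually finite, and we regard $\Gamma$ as a subgroup of its profinite completion $\widehat\Gamma$. Elements of $\Gamma$ are called *discrete*.
- For $X\subset\Gamma$, its closure in $\widehat\Gamma$ is $\overline X$. It is *separable* if $\overline X\cap\Gamma=X$.
- We use freely that $\widehat{\mathbb Z}/\mathbb Z$ is torsion-free. In particular, a unit of $\widehat{\mathbb Z}$ with a nonzero integer multiple in $\mathbb Z$ is $\pm1$.

## 1. Finite group invariants and profinite completions

In this section, we turn the hypotheses of the main theorems into isomorphisms of profinite groups.

### 1.1. Marked manifolds

Fix a closed surface $\Sigma$ whose components $\Sigma_i$ have positive genus. A connected 3-manifold $M$ with $\partial M=\Sigma$ carries homomorphisms $\iota_i\colon\pi_1\Sigma_i\to\pi_1M$, defined up to conjugacy.

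A **boundary condition** for a finite group $G$ is a tuple $\beta=(\beta_i)$ of conjugacy classes of homomorphisms $\pi_1\Sigma_i\to G$. Set
$$n_G(M;\beta)=\#\{\rho\colon\pi_1M\to G \mid \rho\iota_i\in\beta_i\text{ for all }i\}.$$
Up to factors depending only on $(G,\beta)$, these numbers are the coordinates of the Dijkgraaf–Witten vector of $M$ [FQ].

**Definition 1.1.** An isomorphism $\Phi\colon\widehat{\pi_1M}\to\widehat{\pi_1M'}$ is **marked** if each $\Phi\iota_i$ is conjugate to $\iota_i'$ by an element of $\widehat{\pi_1M'}$.

**Lemma 1.2.** *Let $\mathfrak S$ be a finite group of orientation-preserving diffeomorphisms of $\Sigma$. Write $M^\sigma$ for $M$ with its boundary identification changed by $\sigma$. Suppose that, for all $G$ and $\beta$,*
$$\sum_{\sigma\in\mathfrak S}n_G(M^\sigma;\beta)=\sum_{\sigma\in\mathfrak S}n_G(M'^\sigma;\beta).$$
*Then there is a marked isomorphism $\widehat{\pi_1M^\sigma}\to\widehat{\pi_1M'}$ for some $\sigma$.*

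*Proof.* Sort homomorphisms by their images and induct on $|G|$. This shows that the same equality holds when only surjections are counted.

Let $U$ be an open normal subgroup of $\widehat{\pi_1M'}$, let $G$ be the quotient, and let $\beta$ be the boundary condition of the quotient map. The finite set of pairs $(\sigma,\rho)$, with $\rho\colon\pi_1M^\sigma\to G$ a surjection satisfying $\beta$, is then nonempty. These sets form an inverse system as $U$ varies. A point of the limit gives $\sigma$ and a continuous surjection $\Phi$, which satisfies the marking condition by compactness.

By symmetry there is also a surjection in the other direction. Finitely generated profinite groups are Hopfian, so $\Phi$ is an isomorphism. ∎

### 1.2. The invariants of a tangle

An object of $\mathcal Z_G$ is a graded vector space $V=\bigoplus_{g\in G}V_g$ with an action of $G$ such that $hV_g=V_{hgh^{-1}}$. The braiding is $v\otimes w\mapsto gw\otimes v$ for $v\in V_g$. The characters $\chi_V(g,h)=\operatorname{tr}(h\mid V_g)$ span the conjugation-invariant functions on commuting pairs.

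The **exterior** $E_T$ of a tangle is the complement of an open tubular neighborhood of $T$ in the 3-ball, or in $S^3$ if $T$ is a link. Each component $c$ has a meridian $\mu_c$ and a framed longitude $\lambda_c$. For an arc, the meridian is taken at the initial point, and the longitude is closed up by standard paths on the boundary sphere.

Regard $Z_V(T)$ as a linear map from the copies of $V$ at the initial points of the arcs to the copies at their terminal points. Evaluating it on a diagram, and using the Wirtinger presentation, gives
$$Z_V(T)=\sum_{\rho\colon\pi_1E_T\to G}\ \prod_{\text{circles }c}\chi_V(\rho\mu_c,\rho\lambda_c)\ \bigotimes_{\text{arcs }c}\rho(\lambda_c)\big|_{V_{\rho\mu_c}} .\tag{1}$$
Here each operator is extended by zero on the other graded pieces. Depending on conventions, $\lambda_c$ may be replaced by its inverse.

**Lemma 1.3.** *Under the hypothesis of Theorem 0.1, there is a bijection between the components of $T$ and $T'$, preserving endpoints, such that the resulting identification $\partial E_T=\partial E_{T'}$ admits a marked isomorphism.*

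*Proof.* Taking $G=1$ and $\dim V=2$ shows that the tangles pair their endpoints in the same way and have the same number of circles. Number the circles. The framings now identify the two boundaries.

Let $R\in\mathcal Z_G$ have basis $e_{g,k}\in R_g$, indexed by $G\times G$, with $he_{g,k}=e_{hgh^{-1},hk}$. Take $V=R\oplus V'$. The matrix coefficients of (1) in the summand $R$ prescribe $\rho(\mu_c)$ and $\rho(\lambda_c)$ for all arcs. Equivalently, they prescribe the restriction of $\rho$ to the boundary component containing the arcs.

Each such coefficient is a polynomial in $\chi_V$. As $V'$ varies, $\chi_V$ ranges over a Zariski-dense set of invariant functions. So the polynomials for $T$ and $T'$ agree. Their coefficients count homomorphisms with a prescribed multiset of conjugacy classes on the boundary tori of the circles. Apply Lemma 1.2, with $\mathfrak S$ the group permuting these tori. ∎

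## 2. Discrete elements of profinite completions

We use the following known facts.

- **(S1)** Let $\Gamma$ be a finitely generated free group or the fundamental group of a cusped manifold. Two elements of $\Gamma$ which are conjugate in $\widehat\Gamma$ are conjugate in $\Gamma$. The centralizer of $g\in\Gamma$ in $\widehat\Gamma$ is the closure of its centralizer $C(g)\subset\Gamma$. See [HWZ] and [Mi, Proposition 3.2].
- **(S2)** In a free group, every product of finitely many finitely generated subgroups is separable [RZ1].
- **(S3)** In the group of a cusped manifold, double cosets of abelian subgroups are separable [HWZ].
- **(S4)** In the completion of such a group, the closures of the cusp subgroups form a malnormal family [WZ2, Lemma 4.5].

**Lemma 2.1.** *Let $A\le\Gamma$ be a subgroup and $X\subset\Gamma$ a subset. Suppose that $A\cap X$ is finite, and that $A_0X$ is separable for every finite-index subgroup $A_0\le A$. Then $\overline A\cap\overline X=A\cap X$.*

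*Proof.* Let $z\in\overline A\cap\overline X$, and let $U$ be an open normal subgroup of $\widehat\Gamma$. Put $A_0=A\cap U$ and choose $a\in A\cap zU$. Then $az^{-1}\in\overline{A_0}$, so
$$a\in\overline{A_0X}\cap\Gamma=A_0X.$$
Hence $zU$ meets $A\cap X$. This holds for all $U$, and $A\cap X$ is finite, so $z\in A\cap X$. ∎

**Lemma 2.2.** *Let $\Gamma$ be the group of a cusped manifold. If $y\in\widehat\Gamma$ conjugates two noncommuting elements $g_1,g_2\in\Gamma$ into $\Gamma$, then $y\in\Gamma$.*

*Proof.* By (S1), $y\in u_i\overline{C(g_i)}$ for some $u_1,u_2\in\Gamma$. Thus $u_1^{-1}y$ lies in the closures of both $C(g_1)$ and $u_1^{-1}u_2C(g_2)$. The two centralizers are abelian and intersect trivially. Lemma 2.1 and (S3) now give $u_1^{-1}y\in\Gamma$. ∎

## 3. Closed orbits and curves in a fiber

Let $N,N'$ be cusped manifolds with groups $\Gamma,\Gamma'$. An isomorphism $\Phi\colon\widehat\Gamma\to\widehat{\Gamma'}$ **preserves cusps** if it matches the conjugates of the closures of the cusp subgroups on the two sides. This property passes to corresponding finite covers.

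Throughout this section, $\Phi$ preserves cusps, and $\psi\colon\Gamma\to\mathbb Z$ and $\psi'\colon\Gamma'\to\mathbb Z$ are primitive fibered classes with
$$\widehat{\psi'}\circ\Phi=\widehat\psi.$$
Write $S,S'$ for the fibers, $F,F'$ for their free fundamental groups, and $f,f'$ for the pseudo-Anosov monodromies. The kernel of $\widehat\psi$ is $\widehat F$. So $\Phi(\widehat F)=\widehat{F'}$ and $\Phi(\Gamma)\subset\widehat{F'}\,\Gamma'$.

**Observation 3.1.** The isomorphism $\widehat F\to\widehat{F'}$ matches the conjugates of the closures of the boundary subgroups. Indeed, $\psi$ is nonzero on each cusp subgroup $P$. Hence $\overline P\cap\widehat F=\overline{P\cap F}$ and $\widehat\Gamma=\widehat F\,\Gamma\,\overline P$. The subgroups in question are therefore the intersections of $\widehat F$ with the conjugates of the groups $\overline P$.

### 3.1. Closed orbits

The argument for the next lemma is Liu's [Li].

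**Lemma 3.2.** *Let $\gamma\in\Gamma$ represent a closed orbit of the suspension flow of $f$ through a nonsingular interior point. Then $\gamma$ is loxodromic, and $\Phi(\gamma)$ is conjugate to a discrete element.*

*Proof.* Put $k=\psi(\gamma)>0$. The elements of $\psi^{-1}(k)$ act on the universal cover of $S$ as the lifts of $f^k$. Their $F$-conjugacy classes label the Nielsen classes of fixed points of $f^k$. Only finitely many of these classes are nonempty [Ji].

Consider the completion of the universal cover in its singular flat metric. The lift $\gamma$ has just one fixed point there. Otherwise it would preserve the geodesic segment joining two fixed points, while rescaling its horizontal and vertical lengths. It follows that $\gamma$ fixes no puncture, so it is loxodromic. It also follows that its Nielsen class is a single point, of index $\pm1$.

Let $E\le F$ be the intersection of all subgroups of index at most $j$, and define $E'\le F'$ likewise. Then $\Phi(\overline E)=\overline{E'}$. For $\delta\in\psi^{-1}(k)$, apply the Lefschetz formula to the induced map of the cover of $S$ with group $E$:
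$$1-\operatorname{tr}\bigl(\delta\mid H_1(E)\bigr)=|C_{F/E}(\delta)|\sum_{[\epsilon]}\operatorname{ind}(\epsilon).\tag{2}$$
The sum is over the Nielsen classes $[\epsilon]$ which are $F$-conjugate to $\delta$ modulo $E$.

Two elements of $\psi^{-1}(k)$ are $F$-conjugate exactly when they are conjugate in $\psi^{-1}(k\mathbb Z)$. By (S1) for this group, once $j$ is large no other nonempty class is conjugate to $\gamma$ modulo $E$. So (2) is nonzero for $\delta=\gamma$.

Choose $\gamma_j'\in\Gamma'$ congruent to $\Phi(\gamma)$ modulo $\overline{E'}$. The actions of $\gamma$ and $\gamma_j'$ on first homology become isomorphic after tensoring with $\widehat{\mathbb Z}$, so they have the same trace. Formula (2) for $f'$ now shows that $\gamma_j'$ is conjugate modulo $E'$ to a representative of one of the finitely many nonempty Nielsen classes of $f'^k$. One class occurs for infinitely many $j$. By compactness, $\Phi(\gamma)$ is conjugate to its representative. ∎

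### 3.2. Crossing curves

Give the interiors of $S$ and $S'$ hyperbolic structures of finite area. Say that $a\in F$ **crosses** $d\in F$ if both are hyperbolic and their axes meet transversely. The set
$$\mathrm{Cr}(a,d)=\{g\in F\mid a\text{ crosses }gdg^{-1}\}$$
is a finite union of double cosets $\langle a\rangle g\langle d\rangle$. The sign of the crossing is constant on each.

Let $E\le F$ be normal of finite index $n$, and let $y\in F$. On the cover of $S$ with group $E$, the algebraic intersection number of $a^n$ and $yd^ny^{-1}$ is the sum of the crossing signs over
$$\langle a^n\rangle\backslash\bigl(Ey\cap\mathrm{Cr}(a,d)\bigr)/\langle d^n\rangle .\tag{3}$$

**Lemma 3.3.** *Suppose that $a$ crosses $d$, that $\Phi(a)\in F'$, and that $\Phi(d)$ is conjugate in $\widehat{F'}$ to a discrete element. Then $z^{-1}\Phi(d)z\in F'$ for some $z\in\overline{\langle\Phi(a)\rangle}$.*

*Proof.* Write $a'=\Phi(a)$ and $\Phi(d)=yd'y^{-1}$, with $d'\in F'$ and $y\in\widehat{F'}$. By (S2), every sufficiently small finite-index normal subgroup $E\le F$ satisfies
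$$E\cap\mathrm{Cr}(a,d)\subset\langle a\rangle\langle d\rangle.$$
By (3), $a^n$ and $d^n$ then have nonzero intersection number on the corresponding cover.

Let $E'\le F'$ correspond to $E$. Cap off the boundaries of the two covers by disks. By Observation 3.1, $\Phi$ induces an isomorphism between the completed fundamental groups of these closed surfaces. Surface groups are good in the sense of Serre. So this isomorphism preserves the cup product modulo any integer $m$, up to a unit, and hence also the intersection form.

Choose $y_0\in F'\cap y\overline{E'}$. Taking $m$ large shows that $a'^n$ and $y_0d'^ny_0^{-1}$ have nonzero intersection number. By (3), $E'y_0$ meets $\mathrm{Cr}(a',d')$. As $E$ was arbitrarily small, $y$ lies in the closure of $\mathrm{Cr}(a',d')$. Thus
$$y\in\overline{\langle a'\rangle}\,g\,\overline{\langle d'\rangle}$$
for some $g\in F'$, which proves the lemma. ∎

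**Lemma 3.4.** *Suppose that $d$ crosses two noncommuting elements $a_1,a_2$ with $\Phi(a_i)\in F'$, and that $\Phi(d)$ is conjugate in $\widehat{F'}$ to a discrete element. Then $\Phi(d)\in F'$.*

*Proof.* Put $a_i'=\Phi(a_i)$. Lemma 3.3 gives
$$\Phi(d)=z_1d_1z_1^{-1}=z_2d_2z_2^{-1},\qquad d_i\in F',\quad z_i\in\overline{\langle a_i'\rangle}.$$
By (S1), $d_2=ud_1u^{-1}$ for some $u\in F'$, and $z_1^{-1}z_2u\in\overline{\langle e\rangle}$, where $e$ generates $C(d_1)$. Therefore $z_1$ lies in the closures of both
$$A=\langle a_1'\rangle\qquad\text{and}\qquad X=\langle a_2'\rangle u\langle e\rangle .$$

We claim that $A\cap X$ is finite. Since $d$ does not commute with $a_1$, the element $e$ does not commute with $a_1'$. So $a_1'$ shares no fixed point in $\partial F'$ with $e$, nor with $a_2'$. Suppose that
$$a_1'^{\,n}e^{m}=a_2'^{\,l}u$$
had solutions with $|n|\to\infty$. The left sides would accumulate at a fixed point of $a_1'$. The right sides can accumulate only at fixed points of $a_2'$. This contradiction proves the claim.

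Lemma 2.1 and (S2) give $z_1\in F'$, and so $\Phi(d)\in F'$. ∎

The following is the main result of this section.

**Proposition 3.5.** *Suppose that $\Phi(b)$ is conjugate to a discrete element for some $b\in F$ which is loxodromic in $\Gamma$. Then $\Phi(\Gamma)=\Gamma'$ after composing $\Phi$ with an inner automorphism.*

*Proof.* Normalize so that $\Phi(b)\in F'$. Let $\mathcal B\subset F$ be the $\Gamma$-conjugacy class of $b$. Since $\Phi(\Gamma)\subset\widehat{F'}\Gamma'$, the image of each element of $\mathcal B$ is conjugate in $\widehat{F'}$ to a discrete element.

The subsurface filled by the curves $f^k(b)$, $k\in\mathbb Z$, is essential and $f$-invariant. As $f$ is pseudo-Anosov, it is all of $S$. So finitely many of these closed geodesics cut $S$ into disks and once-punctured disks. The lifted regions in $\mathbb H^2$ are convex and have at most one ideal point. Consequently, *every complete geodesic in $\mathbb H^2$ is crossed by the axis of an element of $\mathcal B$.*

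Choose $c\in\mathcal B$ crossing $b$. By Lemma 3.3, we can conjugate $\Phi$ by an element of $\overline{\langle\Phi(b)\rangle}$ so that $\Phi(c)$ is also discrete. The group
$$\Delta=\{g\in F\mid\Phi(g)\in F'\}$$
is then a non-elementary Fuchsian group. Its limit set $\Lambda$ is perfect, and the endpoint pairs of its hyperbolic elements are dense in $\Lambda\times\Lambda$. Hence, if the axis of $d\in\mathcal B$ crosses a geodesic with both ends in $\Lambda$, then $d$ crosses two noncommuting elements of $\Delta$. By Lemma 3.4, such a $d$ belongs to $\Delta$.

Suppose that the complement of $\Lambda$ in the circle had a component $I$. The geodesic joining the ends of $I$ is crossed by the axis of some $d\in\mathcal B$. Then $d\in\Delta$, although $d$ has a fixed point in $I$. This is impossible. So $\Lambda$ is the whole circle, and therefore $\mathcal B\subset\Delta$.

For any $g\in\Gamma$, the element $\Phi(g)$ now conjugates $\Phi(b)$ and $\Phi(c)$ into $\Gamma'$. Lemma 2.2 gives $\Phi(\Gamma)\subset\Gamma'$. The subgroup $\Phi(F)\le F'$ is finitely generated and dense, so it equals $F'$ by (S2). Since $\psi'\Phi=\psi$ is onto, $\Phi(\Gamma)=\Gamma'$. ∎

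## 4. Hyperbolic pieces

In this section, we remove the fibering hypothesis. We use three known results about cusped manifolds.

- **(H1)** (Wise [Ws], Agol [Ag].) The fundamental group is virtually RFRS. In particular, every nontrivial element has a power with nonzero class in the rational homology of some finite cover. There are finite covers with arbitrarily many fibered faces.
- **(H2)** (Liu [Li, Theorems 1.2 and 1.3].) An isomorphism of profinite completions acts on the completed torsion-free first homology as $\mu\widehat A$. Here $\mu\in\widehat{\mathbb Z}^\times$, and $A$ is an isomorphism of the torsion-free first homology groups whose dual matches fibered classes.
- **(H3)** (Fried [Fr1, Fr2].) Fix a fibration and a Markov partition for its monodromy. The closed cone on its fibered face consists of the classes which are nonnegative on all closed paths in the transition graph.

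**Theorem 4.1.** *Let $N,N'$ be cusped manifolds, and let $\Phi\colon\widehat\Gamma\to\widehat{\Gamma'}$ preserve cusps. Suppose that $\Phi(g)$ is conjugate to a discrete element for some nontrivial $g\in\Gamma$. Then, up to an inner automorphism, $\Phi$ is induced by a diffeomorphism $N\to N'$.*

*Proof.* Normalize so that $\Phi(g)\in\Gamma'$. By (H1), choose a finite-index subgroup $\Gamma_0\le\Gamma$ with two properties:

- a power of $g$ lies in $\Gamma_0$ and is nonzero in $H_1(\Gamma_0;\mathbb Q)$;
- there are primitive fibered classes $\psi_1,\psi_2$ of $\Gamma_0$ whose faces are neither equal nor opposite.

Let $\Gamma_0'\le\Gamma'$ be the corresponding subgroup, and apply (H2) to these subgroups. A nonzero integral class is carried to an integral class, so $\mu=\pm1$. Hence there are primitive fibered classes $\psi_i'$ of $\Gamma_0'$ with $\widehat{\psi_i'}\Phi=\widehat{\psi_i}$. Section 3 applies to both.

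We next find a nonsingular interior closed orbit of the flow of $\psi_2$ on which $\psi_1$ vanishes. Neither $\psi_1$ nor $-\psi_1$ lies in the closed fibered cone of $\psi_2$. By (H3), the transition graph has closed paths $u,v$ with
$$p=\psi_1(u)>0,\qquad q=-\psi_1(v)>0.$$
The graph is strongly connected. Inserting high powers of $u$ and $v$ into a fixed closed path through all vertices, we may assume that $u$ and $v$ have a common base vertex.

The closed paths $u^{jq}v^{jp}$ are killed by $\psi_1$. They are primitive for $j\ge2$, because $u$ and $v$ do not commute in the free fundamental group of the graph. Markov coding is finite-to-one, and there are only finitely many singular or boundary orbits. So one of these paths codes an orbit of the required kind.

Let $b\in\Gamma_0$ represent it. Lemma 3.2, applied to $\psi_2$, shows that $b$ is loxodromic and that $\Phi(b)$ is conjugate to a discrete element. Proposition 3.5, applied to $\psi_1$, lets us normalize so that $\Phi(\Gamma_0)=\Gamma_0'$.

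For any $\gamma\in\Gamma$, the element $\Phi(\gamma)$ conjugates the image of the normal core of $\Gamma_0$ into $\Gamma'$. By Lemma 2.2, it is discrete. Thus $\Phi(\Gamma)$ is a dense subgroup of finite index in $\Gamma'$, and so equals $\Gamma'$. Mostow–Prasad rigidity supplies the diffeomorphism. ∎

## 5. Torus decompositions

Let $X,X'$ be closed irreducible 3-manifolds, each with a nontrivial JSJ decomposition containing a hyperbolic piece. Let $\Phi\colon\widehat{\pi_1X}\to\widehat{\pi_1X'}$ be an isomorphism.

By [WZ3, Theorem 4.3], there is a $\Phi$-equivariant isomorphism between the profinite Bass–Serre trees of the two decompositions. By [WZ1], the stabilizers are the completions of the groups of the pieces and tori. We therefore obtain:

- an incidence-preserving correspondence between the pieces, $N_v\leftrightarrow N_v'$, and between the tori, $T_e\leftrightarrow T_e'$;
- isomorphisms $\Phi_v\colon\widehat{\pi_1N_v}\to\widehat{\pi_1N_v'}$, defined up to inner automorphisms;
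- isomorphisms $\Phi_e\colon H_1(T_e;\widehat{\mathbb Z})\to H_1(T_e';\widehat{\mathbb Z})$, to which the $\Phi_v$ restrict up to conjugacy.

Call $e$ **integral** if $\Phi_e$ carries $H_1(T_e;\mathbb Z)$ onto $H_1(T_e';\mathbb Z)$.

Each piece is hyperbolic, or is Seifert fibered over a hyperbolic orbifold (a **large** Seifert piece), or is the twisted interval bundle $K$ over the Klein bottle. Corresponding pieces have the same type. Indeed, only $K$ has a virtually abelian group, and the boundary subgroups are malnormal in the hyperbolic case, by (S4), but not in the Seifert case.

**Observation 5.1.** If a diffeomorphism of hyperbolic pieces induces $\Phi_v$ up to an inner automorphism, then it carries each boundary torus $T_e$ to $T_e'$ and induces $\Phi_e$. This follows from (S4).

### 5.1. Seifert pieces

The base group of a large Seifert piece is a free product of cyclic groups, and is not virtually cyclic. Its completion has no nontrivial procyclic normal subgroup. The conjugacy classes of maximal nontrivial finite subgroups of the completion correspond to the cone points [RZ2, §9.1]. So $\Phi_v$ carries the closure of the fiber subgroup $\langle h\rangle$ onto that of $\langle h'\rangle$, and it matches cone points.

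**Lemma 5.2.** *Let $N_v$ be a large Seifert piece with an integral boundary torus.*

1. *On each boundary torus, in bases consisting of the fiber and a section, $\Phi_e$ has the form $\begin{pmatrix}\pm1&n\\0&\pm1\end{pmatrix}$ with $n\in\widehat{\mathbb Z}$.*
2. *If all the boundary tori are integral, there is a diffeomorphism $N_v\to N_v'$ inducing every $\Phi_e$.*

*Proof.* The base is orientable exactly when $h$ is central, so the two bases are both orientable or both not. Suppose first that they are orientable. Write
$$\pi_1N_v=\Bigl\langle h,x_l,y_l,d_i,q_j\ \Big|\ h\text{ central},\ q_j^{a_j}h^{b_j},\ \prod[x_l,y_l]\prod d_i\prod q_j\Bigr\rangle,$$
where the $d_i$ are boundary sections. Use primes for $N_v'$.

Modulo fibers, $\Phi_v$ sends $d_i$ to a conjugate of $d_i'^{\,\nu_i}$ and $q_j$ to a conjugate of $q_j'^{\,\kappa_j}$, and $a_j=a_j'$. The genera agree, by comparing abelianizations of the base groups. In the abelianized base group, the last relation shows that
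$$\sum\nu_id_i'+\sum\kappa_jq_j'$$
lies in the span of $\sum d_i'+\sum q_j'$ and the elements $a_jq_j'$. So all the $\nu_i$ equal one element $\nu$, and $\kappa_j\equiv\nu\pmod{a_j}$.

The integral torus forces $\nu=\pm1$ and $\Phi_v(h)=h'^{\pm1}$. This proves (1).

Reorient the fiber and base of $N_v'$ so that both signs are positive. Up to conjugacy,
$$\Phi_v(d_i)=d_i'h'^{n_i},\qquad\Phi_v(q_j)=q_j'h'^{m_j}.$$
The relation for $q_j$ gives $b_j'=b_j+a_jm_j$, so $m_j\in\mathbb Z$. The class of $h'$ has infinite order in $H_1(N_v')$, so the last relation gives $\sum n_i+\sum m_j=0$.

Under the hypothesis of (2), the $n_i$ are integers as well. The curves $d_i'h'^{n_i}$ and $q_j'h'^{m_j}$ then bound a section away from the exceptional fibers. With respect to this section, $N_v'$ has Seifert invariants $(a_j,b_j)$. This gives the required diffeomorphism.

If the bases are non-orientable, apply the preceding argument to the double covers defined by the centralizers of $h$ and $h'$. Every boundary torus and exceptional fiber lifts to two copies of itself, so (1) follows.

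For (2), the result upstairs shows that the $\Phi_e$ all preserve the boundary orientations or all reverse them. Orient $N_v'$ so that they preserve them. The two pieces have the same base surface, the same fractions $b_j/a_j$ modulo $1$, and the same Euler number relative to corresponding boundary sections. This is because each of these data is determined by its double upstairs. The classification of Seifert fibrations gives a diffeomorphism inducing $\pm\Phi_e$ on each torus. Each sign can be corrected by sliding that boundary component around an orientation-reversing loop in the base. ∎

**Observation 5.3.** Write $\pi_1K=\langle x,y\mid xyx^{-1}=y^{-1}\rangle$. Its boundary subgroup is $\langle x^2,y\rangle$. The two fiber slopes $x^2$ and $y$ span the eigenspaces of conjugation by $x$. So $\Phi_e$ is diagonal in this basis. If $e$ is integral, $\Phi_e$ is a diagonal matrix of signs, and every such matrix is induced by a diffeomorphism of $K$.

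### 5.2. Gluing

**Theorem 5.4.** *Suppose that one JSJ torus is integral. Then there is a diffeomorphism $\varphi\colon X\to X'$ carrying each $N_v$ to $N_v'$ and inducing $\Phi_v$, up to an inner automorphism, on every hyperbolic piece.*

*Proof.* We show that if one boundary torus of a piece is integral, then all are. For a hyperbolic piece, this follows from Theorem 4.1 and Observation 5.1. The piece $K$ has only one boundary torus.

Consider a large Seifert piece and one of its boundary tori $T_e$. The map $\Phi_e$ has the form given in Lemma 5.2(1), in bases $(h,d)$ and $(h',d')$. There are two cases.

- The piece on the other side of $T_e$ is hyperbolic. Since $\Phi_e(h)=\pm h'$, Theorem 4.1 applies to it. So $e$ is integral.
- The piece on the other side is Seifert fibered. It has a fiber slope $s=ph+qd$, and $q\ne0$ by minimality of the JSJ decomposition. Moreover
$$\Phi_e(s)=\kappa(p'h'+q'd'),\qquad\kappa\in\widehat{\mathbb Z}^\times,\quad p',q'\in\mathbb Z.$$
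The second coordinate gives $\kappa=\pm1$. The first then gives $qn\in\mathbb Z$, so $n\in\mathbb Z$. Again $e$ is integral.

As the JSJ graph is connected, all tori are integral. Theorem 4.1, Lemma 5.2(2) and Observation 5.3 provide diffeomorphisms of all the pieces. On each torus, the two adjacent diffeomorphisms both induce $\Phi_e$, so they are isotopic there. They therefore glue. ∎

## 6. Manifolds with boundary and the proof of completeness

**Theorem 6.1.** *Let $M,M'$ have the same n onempty boundary $\Sigma$, with no spherical component, and let neither have a closed prime summand. If there is a marked isomorphism $\Phi\colon\widehat{\pi_1M}\to\widehat{\pi_1M'}$, then $M$ and $M'$ are diffeomorphic relative to $\Sigma$.*

*Proof.* **Step 1: compressing the boundary.** By residual finiteness, $\iota_i$ and $\iota_i'$ have the same kernel. Choose a maximal system of disjoint, essential, pairwise non-parallel simple closed curves on $\Sigma$ lying in these kernels. Attach 2-handles to $\Sigma_i\times[0,1]$ along the curves, and fill the resulting spheres, to obtain compression bodies $W_i$. Denote the components of their inner boundaries by $\Sigma_\alpha$.

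The prime summands of $M$ have boundary, and so are irreducible. By Dehn's lemma, the $W_i$ embed disjointly in them, with outer boundary $\Sigma_i$. Let $M_j$ be the complementary components. They are irreducible, and they have incompressible boundary by maximality and the loop theorem.

We recover $M$ by gluing the $M_j$ to the $W_i$ and taking the connected sum of the resulting components. The same holds for $M'$, with the same $W_i$. So it suffices to match the $M_j$ with the $M_j'$, relative to the surfaces $\Sigma_\alpha$.

The group $\pi_1M$ is the free product of the $\pi_1M_j$ and a free group. Each $\pi_1\Sigma_\alpha$ lies in the image of some $\iota_i$. So $\Phi$ is conjugate to the identity on it.

**Step 2: capping.** By Myers [My], a handlebody bounded by $\Sigma_\alpha$ contains a knot whose exterior $Y_\alpha$ is irreducible, boundary-irreducible, atoroidal and anannular. Glue a figure-eight knot exterior $H_\alpha$ to the boundary torus of this knot, and call the result $Q_\alpha$. Then $\partial Q_\alpha=\Sigma_\alpha$, and $\pi_1\Sigma_\alpha$ is malnormal in $\pi_1Q_\alpha$. Attach the caps $Q_\alpha$ to the $M_j$ and $M_j'$, to get closed irreducible manifolds $X_j$ and $X_j'$.

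Amalgamating $\pi_1M$ with all the $\pi_1Q_\alpha$ gives the free product of the $\pi_1X_j$ and a free group. This is the group of a closed 3-manifold. The isomorphism $\Phi$ extends to the completions of these amalgams, acting by a conjugation on each $\pi_1Q_\alpha$. The same construction applied to $\Phi^{-1}$ gives the inverse.

By [WZ3, Theorem A], after reindexing, this extension carries each $\widehat{\pi_1X_j}$ to a conjugate of $\widehat{\pi_1X_j'}$. Free factors of a profinite free product form a malnormal family [RZ2, Theorem 9.1.12]. So $X_j$ and $X_j'$ contain the same caps. We obtain isomorphisms
$$\Phi_j\colon\widehat{\pi_1X_j}\to\widehat{\pi_1X_j'}$$
which are conjugate to the identity on the group of each cap.

**Step 3: a diffeomorphism of the capped manifolds.** Each $H_\alpha$ is a hyperbolic JSJ piece. Since $Y_\alpha$ is atoroidal and anannular, it can be taken to lie in a single JSJ piece $N_\alpha$. This piece is hyperbolic. Indeed, $\pi_1Y_\alpha$ contains $\mathbb Z^2$, is not virtually abelian, and has no nontrivial cyclic normal subgroup, so it embeds in no Seifert group. Define $N_\alpha'\subset X_j'$ in the same way.

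A nonabelian group fixes at most one vertex of the profinite JSJ tree, because edge stabilizers are abelian. Hence $\Phi_j$ matches $H_\alpha$ with $H_\alpha$ and $N_\alpha$ with $N_\alpha'$. In particular, $\partial H_\alpha$ is integral. Theorem 5.4 gives a diffeomorphism $\varphi\colon X_j\to X_j'$.

On $\pi_1Y_\alpha$, the map $\varphi_*$ is the inclusion followed by conjugation by an element of $\widehat{\pi_1N_\alpha'}$. By Lemma 2.2, this element is discrete. So $\varphi|_{Y_\alpha}$ is homotopic to the inclusion.

**Step 4: removing the caps.** We isotope $\varphi$ to be the identity on the surfaces $\Sigma_\alpha$, one at a time. Suppose that some caps are already preserved, with $\varphi$ the identity on their boundaries. Let $C\subset X_j'$ be the complement of their interiors, and let $Q_\alpha$ be the next cap.

The boundary subgroups of the caps are malnormal. So, by Bass–Serre theory, $\varphi|_{Y_\alpha}$ is homotopic to the inclusion within $C$. By [Wa, Corollary 5.5], an isotopy supported in $C$ arranges that $\varphi(\Sigma_\alpha)=\Sigma_\alpha$.

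Consider the Bass–Serre tree of the splitting along $\Sigma_\alpha$. The group $\pi_1Y_\alpha$ fixes just one vertex, and its stabilizer is $\pi_1Q_\alpha$. It follows that $\varphi(Q_\alpha)=Q_\alpha$, and that $\varphi_*$ acts on $\pi_1\Sigma_\alpha$ as conjugation by an element of $\pi_1Q_\alpha$. By malnormality, this automorphism of $\pi_1\Sigma_\alpha$ is inner. So $\varphi|_{\Sigma_\alpha}$ is isotopic to the identity.

When all the caps have been treated, $\varphi$ restricts to a diffeomorphism $M_j\to M_j'$ relative to the boundary. ∎

*Proof of Theorem 0.3.* Apply Lemma 1.2 with $\mathfrak S$ trivial, and then Theorem 6.1. ∎

*Proof of Theorem 0.1.* We may assume that the tangles are nonempty. Their exteriors lie in $S^3$, so by Alexander's theorem they have no closed prime summands. Lemma 1.3 and Theorem 6.1 give a diffeomorphism $E_T\to E_{T'}$ extending the identification of boundaries.

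This diffeomorphism extends over the tubular neighborhoods, and the extension carries $T$ to $T'$ as framed oriented tangles. For links, it is an orientation-preserving diffeomorphism of $S^3$. Otherwise it is a diffeomorphism of the ball fixing the boundary. In both cases it is isotopic to the identity, relative to any boundary, by Cerf [Ce]. ∎

*Proof of Corollary 0.2.* A nullhomotopy of the Gauss map orients a tangle and frames its normal bundle. This defines a braided monoidal functor from the homotopy category of $\mathsf{Bord}_1^{\mathsf{fr}}(\mathbb R^2)$ to the category of framed oriented tangles.

On a component with fixed orientation and fixed boundary data, the homotopy classes of nullhomotopies form a torsor over $\pi_2S^2$. The framings form a torsor over $\pi_1\mathrm{SO}(2)$. The map between these torsors is equivariant for the injective connecting homomorphism $\pi_2S^2\to\pi_1\mathrm{SO}(2)$. So the functor is faithful.

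Its composite with $Z_V$ sends the generating object to $V$. By the uniqueness in [AF], this composite is the functor classified by $V$. Now apply Theorem 0.1. ∎

## References

- [Ag] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).
- [AF] D. Ayala and J. Francis, *The Tangle Hypothesis: Dimension 1*, arXiv:2410.23965.
- [BF] M. Boileau and S. Friedl, *The profinite completion of 3-manifold groups, fiberedness and the Thurston norm*, in *What's Next?*, Ann. of Math. Stud. 205 (2020).
- [BR] M. Bridson and A. Reid, *Profinite rigidity, fibering, and the figure-eight knot*, ibid.
- [CFW] D. Calegari, M. Freedman and K. Walker, *Positivity of the universal pairing in 3 dimensions*, J. Amer. Math. Soc. 23 (2010).
- [Ce] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois*, Lecture Notes in Math. 53 (1968).
- [Ei] M. Eisermann, *Knot colouring polynomials*, Pacific J. Math. 231 (2007).
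- [FQ] D. Freed and F. Quinn, *Chern–Simons theory with finite gauge group*, Comm. Math. Phys. 156 (1993).
- [FY] P. Freyd and D. Yetter, *Braided compact closed categories with applications to low dimensional topology*, Adv. Math. 77 (1989).
- [Fr1] D. Fried, *Fibrations over $S^1$ with pseudo-Anosov monodromy*, in *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).
- [Fr2] D. Fried, *The geometry of cross sections to flows*, Topology 21 (1982).
- [Fu] L. Funar, *Torus bundles not distinguished by TQFT invariants*, Geom. Topol. 17 (2013).
- [HWZ] E. Hamilton, H. Wilton and P. Zalesskii, *Separability of double cosets and conjugacy classes in 3-manifold groups*, J. London Math. Soc. 87 (2013).
- [Ji] B. Jiang, *Lectures on Nielsen fixed point theory*, Contemp. Math. 14 (1983).
- [Li] Y. Liu, *Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups*, Invent. Math. 231 (2023).
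- [Mi] A. Minasyan, *Hereditary conjugacy separability of right angled Artin groups and its applications*, Groups Geom. Dyn. 6 (2012).
- [My] R. Myers, *Simple knots in compact, orientable 3-manifolds*, Trans. Amer. Math. Soc. 273 (1982).
- [RT] N. Reshetikhin and V. Turaev, *Ribbon graphs and their invariants derived from quantum groups*, Comm. Math. Phys. 127 (1990).
- [RZ1] L. Ribes and P. Zalesskii, *On the profinite topology on a free group*, Bull. London Math. Soc. 25 (1993).
- [RZ2] L. Ribes and P. Zalesskii, *Profinite groups*, 2nd ed., Springer (2010).
- [Sh] M. C. Shum, *Tortile tensor categories*, J. Pure Appl. Algebra 93 (1994).
- [Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
- [Wi] G. Wilkes, *Profinite rigidity of graph manifolds, II: knots and mapping classes*, Israel J. Math. 233 (2019).
- [WZ1] H. Wilton and P. Zalesskii, *Profinite properties of graph manifolds*, Geom. Dedicata 147 (2010).
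- [WZ2] H. Wilton and P. Zalesskii, *Distinguishing geometries using finite quotients*, Geom. Topol. 21 (2017).
- [WZ3] H. Wilton and P. Zalesskii, *Profinite detection of 3-manifold decompositions*, Compos. Math. 155 (2019).
- [Ws] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Stud. 209 (2021).
- [Xu] X. Xu, *Profinite almost rigidity in 3-manifolds*, Adv. Math. (2025).
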